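\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Qbar}{\overline{\mathbf{Q}}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\llangle}{\langle\!\langle}
\newcommand{\rrangle}{\rangle\!\rangle}

\begin{document}

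\title{Split towers of curves with one prescribed prime of bad reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be any prime. We construct an infinite tower of \'etale Galois covers of smooth projective curves over $\Z[1/p]$, with geometrically connected fibres, in which a section splits completely.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Throughout, $p$ is a prime, $\Qbar$ is an algebraic closure of $\Q$, and $G_\Q=\Gal(\Qbar/\Q)$. Curves are smooth and projective, with geometrically connected fibres.

\subsection{The main theorem}

A curve of genus at least $2$ has many \'etale covers, but few of them are Galois over the ground field and have a fibre consisting of rational points. Ihara \cite{Ihara} and Frey--Kani--V\"olklein \cite{FKV} studied whether such covers can have unbounded degree. Over $\Q$, this amounts to asking for the following object.

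\begin{definition}[Split towers]
Let $C$ be a curve over $\Q$ and let $P\in C(\Q)$. A {\em split tower} over $(C,P)$ is a sequence $\cdots\to C_2\to C_1\to C_0=C$ of curves over $\Q$ such that the maps $C_n\to C$ are finite \'etale Galois covers of unbounded degree, and every point of $C_n$ above $P$ is rational.
\end{definition}

Over finite fields, towers of this kind come from Shimura curves and from class field theory \cite{Ihara,Serre}, and they are a basic source of curves with many points. The first examples in characteristic $0$ were found recently by Keller--Pagano \cite{KP} and, independently, by Chenal \cite{Chenal}. These constructions start from a hyperelliptic curve of large genus, which has bad reduction at many primes.

A split tower with good reduction at $q$ gives an asymptotically good tower over $\F_q$. One is thus led to refine the question, and to ask over which rings $\Z[1/N]$ split towers exist. The ring $\Z$ itself is excluded, since by Fontaine \cite{Fontaine} and Abrashkin \cite{Abrashkin} it carries no curve of positive genus. We show that there is no other obstruction.

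\begin{theorem}[Theorem~\ref{Main}]
\label{MainIntro}
For every prime $p$, there are a tower $\cdots\to\cC_2\to\cC_1\to\cC_0$ of curves of genus $\geq 2$ over $\Z[1/p]$ and a section $P\in\cC_0(\Z[1/p])$ such that, for all $n$:
\begin{enumerate}
\item the map $\cC_n\to\cC_0$ is a finite \'etale Galois cover of degree $p^n$;
\item the preimage of $P$ in $\cC_n$ is a disjoint union of $p^n$ sections.
\end{enumerate}
\end{theorem}

Together with the theorem of Fontaine and Abrashkin, this answers the refined question.

\begin{corollary}
Let $S$ be a finite set of primes. There is a split tower over $\Q$ all of whose members have good reduction outside $S$ if and only if $S$ is nonempty.
\end{corollary}

If $g_n$ is the genus of $\cC_n$, then $g_n-1=p^n(g_0-1)$. Thus $\cC_n$ has at least $(g_n-1)/(g_0-1)$ points over every field of characteristic $\neq p$. For $p=2$, we get a single tower that is asymptotically good over all finite fields of odd characteristic. The small primes are perhaps the most surprising cases: for $p\in\{2,3,5,7,13\}$, there is not even a nonzero semistable abelian variety over $\Q$ with good reduction outside $p$ \cite{Schoof}.

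The proof compares two growth rates. Let $\Pi$ be the geometric pro-$p$ fundamental group of $\PP^1-(\{0,\infty\}\cup\mu_p)$, which is free of rank $p+1$. The absolute Galois group of $\Q(\mu_p)$ acts on $\Pi$ through a pro-$p$ group with at most $p$ generators (Proposition~\ref{Count}). This margin of one generator is far too small to apply the Golod--Shafarevich inequality to the Galois coinvariants of $\Pi$. However, it can be amplified by moving down the Zassenhaus filtration $\Pi=\Pi_1\supset\Pi_2\supset\cdots$. The group-theoretic statement is as follows; here $\Phi(\Pi)$ is the Frattini subgroup.

\begin{theorem}[Theorem~\ref{Coinv}]
\label{CoinvIntro}
Let $\Pi$ be a free pro-$p$ group of finite rank $d\geq2$ with a continuous action of $G=G^0\rtimes\Delta$. Assume that $G^0$ is a pro-$p$ group with fewer than $d$ generators acting trivially on $\Pi/\Phi(\Pi)$, and that $\Delta$ is a finite abelian group of exponent dividing $p-1$ acting faithfully on $\Pi/\Phi(\Pi)$. Then for $N\gg0$, the group $\Pi_N$ has an infinite quotient on which $G$ acts trivially.
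\end{theorem}

To see why this should hold, suppose $\Delta$ is trivial, let $s<d$ be the number of generators of $G^0$, and choose $\tau$ with $1/d<\tau<1/s$. Give an element of Zassenhaus degree $n$ the weight $\tau^n$. Since $d\tau>1$, the total weight $w$ of a suitable basis of $\Pi_N$ tends to infinity with $N$. Making $G$ act trivially costs relations of total weight at most $s\tau w$. The weighted Golod--Shafarevich inequality therefore applies as soon as $(1-s\tau)w>1$. For odd $p$, descending from $\Q(\mu_p)$ to $\Q$ requires one more fact: the weight of the basis becomes equidistributed among the characters of $\Delta$ (Proposition~\ref{Equi}).

\subsection{Relation to Golod--Shafarevich towers of arithmetic surfaces}

The closest earlier result is the following.

\begin{theorem}[Keller--Pagano {\cite[\S 1]{KP}}]
There is a regular projective arithmetic surface over $\Z$, with a section, admitting a tower of finite \'etale Galois covers of degrees $2^n$ with geometrically connected generic fibres, in which the section splits completely. The logarithm of the conductor of the generic fibres is $O(g)$, where $g$ is their genus.
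\end{theorem}

Their tower lies over the curve $y^2=\prod_{a=0}^{2b+1}(x-a)$, where $b=2^m-1$ with $m\geq 32768$. The key point is that the number of bad primes is $O(b/\log b)$, and so is small compared to the genus. Chenal \cite{Chenal} starts from a closely related curve (see \cite[\S 1.2]{KP}). He studies the Galois action on its geometric pro-$2$ fundamental group and applies Vinberg's form of the Golod--Shafarevich theorem; we use the same framework. In both works, the required inequality is obtained by adding branch points, which adds bad primes. Here the branch points stay fixed, and the inequality comes from Theorem~\ref{CoinvIntro}.

In one respect we prove less than \cite{KP}: we say nothing about models at the prime $p$. In particular, we do not claim that our towers extend to \'etale towers over $\Z$, and we give no bound on their conductors.

The group-theoretic tools also have a history. The inequality is due to Golod--Shafarevich \cite{GS} and Vinberg \cite{Vinberg}. Its weighted form, and the behaviour of weighted bases under passage to subgroups of index $p$ (a group version of Lazard elimination), are developed by Ershov and Jaikin-Zapirain \cite{Ershov,EJ}. Making inertia finite by imposing very deep relations is the device used by Hajir--Maire--Ramakrishna \cite{HMR} for number fields.

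Finally, if one allows many bad primes, then the count from \cite{KP,Chenal} and the criterion of \S\ref{sec:Quot} give towers that are Galois over the projective line, for every $p$.

\begin{theorem}[Theorem~\ref{Regular}]
For every prime $p$, there is a Galois extension of $\Q(x)$, regular over $\Q$ and with finitely many branch points, whose group is an infinite finitely generated pro-$p$ group.
\end{theorem}

\section{Pro-$p$ covers of the line and their Galois action}
\label{sec:Covers}

This section recalls how $G_\Q$ acts on the pro-$p$ fundamental group of a punctured line, in the Puiseux series formalism of Anderson--Ihara \cite{AI}. We check that Galois stable covers have good reduction (Proposition~\ref{GoodRed}), and bound the number of generators of the group that acts (Proposition~\ref{Count}).

\begin{notation}
\label{NotD}
Let $K=\Q(\mu_p)$, so $K=\Q$ if $p=2$. Fix a finite $G_\Q$-stable set $D\subset\mathcal{O}_K$ containing $0$, of cardinality $d\geq2$. Let $S$ be the set consisting of $p$ and the primes dividing $N_{K/\Q}(a-b)$ for some distinct $a,b\in D$. Write $U\subset\PP^1_{\Z[1/S]}$ for the complement of $\infty$ and of the divisor $\prod_{a\in D}(x-a)=0$.
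\end{notation}

\begin{construction}[The Galois action]
\label{Action}
Let $\mathcal{P}=\bigcup_m\Qbar((x^{1/m}))$ be the algebraically closed field of Puiseux series. Let $M\subset\mathcal{P}$ be the maximal pro-$p$ extension of $\Qbar(x)$ unramified outside $D\cup\{\infty\}$, and put $\Pi=\Gal(M/\Qbar(x))$. By the Riemann existence theorem, $\Pi$ is a free pro-$p$ group of rank $d$. Its inertia subgroups are the conjugates of the procyclic groups generated by certain elements $c_a$, for $a\in D\cup\{\infty\}$.

The group $G_\Q$ acts on $\mathcal{P}$ through the coefficients. It preserves $M$ as $D$ is $G_\Q$-stable, and hence acts continuously on $\Pi$ by conjugation. Each element of $M$ is algebraic over $\Q(x)$, so it has open stabilizer in $G_\Q$. By Galois descent, any $G_\Q$-stable field $\Qbar(x)\subset F\subset M$ thus satisfies $F^{G_\Q}\otimes_\Q\Qbar=F$.
\end{construction}

The next proposition is standard. We include the argument because the particular $\Q$-structure matters.

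\begin{proposition}[Good reduction]
\label{GoodRed}
The action of $G_\Q$ on $\Pi$ is unramified at all primes outside $S$. If $F\subset M$ is a $G_\Q$-stable finite extension of $\Qbar(x)$, then the normalization of $\PP^1_{\Z[1/S]}$ in $F^{G_\Q}$ is a curve over $\Z[1/S]$, and is \'etale over $U$.
\end{proposition}
\begin{proof}
Fix a prime $q\notin S$ and an inertia group $I_q\subset G_\Q$ at $q$. Let $L$ be its fixed field and $R\subset L$ the corresponding strict henselization of $\Z_{(q)}$. Then $D\cup\{\infty\}$ consists of disjoint sections of $\PP^1_R$. By Grothendieck's specialization theorem \cite[XIII, \S 2]{SGA1}, the map $\pi_1(U_{\Qbar})\to\pi_1(U_R)$ is an isomorphism on maximal pro-$p$ quotients.

Let $F'\subset M$ be a finite Galois extension of $\Qbar(x)$. It thus comes from a Galois \'etale cover of $U_R$ with the same group. The function field $E'\subset F'$ of this cover satisfies $E'\otimes_L\Qbar=F'$. By Abhyankar's lemma \cite[XIII, \S 5]{SGA1}, the normalization of $\PP^1_R$ in any field between $L(x)$ and $E'$ is, \'etale locally along each boundary section $y=0$, a disjoint union of Kummer covers $y^{1/m}$ with $m$ a power of $p$. In particular, it is smooth over $R$, and $E'\otimes_{L(x)}L((x))$ is a product of fields $L((x^{1/m}))$.

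As $\mu_m\subset L$, the subfield $E'\subset\mathcal{P}$ lies in $L((x^{1/m}))$, and so is fixed by $I_q$. Since $F'=E'\otimes_L\Qbar$, we conclude that $E'=(F')^{I_q}$ and that $I_q$ commutes with $\Gal(F'/\Qbar(x))$. This gives the first claim.

For the second, take $F'\supset F$. Then $F^{G_\Q}\otimes_\Q L=F^{I_q}$ lies between $L(x)$ and $E'$. Normalization commutes with the ind-\'etale extension $\Z_{(q)}\to R$, so the normalization in the statement is smooth over $\Z_{(q)}$ and \'etale over $U_{\Z_{(q)}}$, for each $q \notin S$. It is projective, and its generic fibre is geometrically connected, so the same holds for all fibres.
\end{proof}

\begin{notation}
\label{NotG}
Let $K_S$ be the maximal pro-$p$ extension of $K$ unramified at the finite places outside $S$. Put $G=\Gal(K_S/\Q)$ and $G^0=\Gal(K_S/K)$. By the Schur--Zassenhaus theorem, we may write $G=G^0\rtimes\Delta$ with $\Delta\simeq\Gal(K/\Q)$ cyclic of order $p-1$. By Kummer theory, the minimal number of generators of $G^0$ is
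\begin{equation}
\label{eq:s}
s=\dim_{\F_p}\big(\mathcal{O}_K[1/S]^\times\otimes\F_p\big)+\dim_{\F_p}\mathrm{Cl}(\mathcal{O}_K[1/S])[p].
\end{equation}
\end{notation}

\begin{lemma}
\label{Frattini}
There is a $G_\Q$-equivariant isomorphism $\Pi/\Phi(\Pi)\simeq\mathrm{Map}(D,\mu_p)$, and the action of $G_\Q$ on $\Pi$ factors through $G$. On $\Pi/\Phi(\Pi)$, the group $G^0$ acts trivially and $\Delta$ acts faithfully.
\end{lemma}
\begin{proof}
The fixed field of $\Phi(\Pi)$ is generated over $\Qbar(x)$ by the $(x-a)^{1/p}$ for $a\in D$, so Kummer theory gives the isomorphism. Thus $\Gal(\Qbar/K)$ acts trivially on $\Pi/\Phi(\Pi)$. The automorphisms of $\Pi$ with this property form a pro-$p$ group \cite[Proposition 5.5]{DDMS}, so the action factors through $G$ by Proposition~\ref{GoodRed}. Finally, $\Delta$ acts faithfully on the factor $\mu_p$ indexed by $0\in D$.
\end{proof}

The only arithmetic estimate needed for the main theorem is the following.

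\begin{proposition}[Counting generators]
\label{Count}
Take $D=\{0\}\cup\mu_p$. Then $S=\{p\}$ and $s\leq p<d$.
\end{proposition}
\begin{proof}
We have $d=p+1$, and each difference of distinct elements of $D$ divides $p$, so $S=\{p\}$. If $p=2$, then \eqref{eq:s} gives $s=2$. If $p$ is odd, then the first term of \eqref{eq:s} is $(p+1)/2$ by the unit theorem. It is then enough to show that the $p$-rank of $\mathrm{Cl}(\mathcal{O}_K)$ is at most $(p-1)/2$. This group is trivial for $p=3$, so assume $p\geq5$.

Write this $p$-rank as $r^++r^-$, according to the action of complex conjugation. The reflection theorem gives $r^+\leq r^-$ \cite[Theorem 10.9]{Washington}, and $p^{r^-}$ divides the relative class number $h^-$. We recall the classical bound for $h^-$ from \cite{Metsankyla}. By \cite[Theorem 4.17]{Washington},
\[ h^-=2p\prod_{\chi\text{ odd}}\Big(-\frac12B_{1,\chi}\Big),\qquad B_{1,\chi}=\sum_{a=1}^{p-1}\chi(a)\Big(\frac ap-\frac12\Big),\]
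where $\chi$ runs over the $(p-1)/2$ odd Dirichlet characters modulo $p$. Parseval's identity gives
\[ \sum_{\chi\text{ odd}}|B_{1,\chi}|^2\leq(p-1)\sum_{a=1}^{p-1}\Big(\frac ap-\frac12\Big)^2\leq\frac{p(p-1)}{12}.\]
By the inequality of arithmetic and geometric means, $h^-\leq2p\,(p/24)^{(p-1)/4}$. For $p\geq5$, this is at most $p^{(p-1)/4}$. Hence $r^++r^-\leq2r^-\leq(p-1)/2$.
\end{proof}

\section{Bases of the Zassenhaus subgroups}
\label{sec:Bases}

This section and the next are purely group-theoretic. Here we construct explicit bases for the terms of the Zassenhaus filtration of a free pro-$p$ group (Construction~\ref{Elim}), and determine how their weight is distributed among the characters of an auxiliary finite group (Proposition~\ref{Equi}).

\begin{notation}
\label{NotPi}
Let $\Pi$ be a free pro-$p$ group of finite rank $d\geq2$. Let $\Delta$ be a finite abelian group of exponent dividing $p-1$ that acts on $\Pi$, and acts faithfully on $\Pi/\Phi(\Pi)$. Characters of $\Delta$ take values in $\F_p^\times$. In generating functions, we regard them as complex valued through a fixed embedding $\F_p^\times\subset\mathbf{C}^\times$.

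Let $\Lambda=\F_p[[\Pi]]$, with augmentation ideal $\mathfrak{m}$, and let $v$ be the $\mathfrak{m}$-adic order on $\Lambda$. By the Magnus isomorphism, the completed group algebra of a free pro-$p$ group with finite basis $B$ is the ring of noncommutative power series in the elements $b-1$ for $b \in B$. In particular, $\mathrm{gr}\,\Lambda$ is the tensor algebra on $\mathfrak{m}/\mathfrak{m}^2=\Pi/\Phi(\Pi)$. For $g\in\Pi$, put $\deg g=v(g-1)$; if $g\neq1$, let $\ini(g)\in\mathrm{gr}\,\Lambda$ be the leading form of $g-1$. The {\em Zassenhaus subgroups}
\[ \Pi_N=\{g\in\Pi\mid\deg g\geq N\}\]
are open and characteristic in $\Pi$.
\end{notation}

\begin{definition}[Good bases]
Let $\Pi'\subset\Pi$ be an open subgroup, so $\Pi'$ is again free of finite rank. A basis $B$ of $\Pi'$ is {\em good} if the forms $\ini(b)$, for $b\in B$, are eigenvectors of $\Delta$ and freely generate a free associative subalgebra of $\mathrm{gr}\,\Lambda$. We then write $\chi_b$ for the character of $\Delta$ on $\ini(b)$, and set
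\[ V_B(\delta,t)=\sum_{b\in B}\chi_b(\delta)\,t^{\deg b}\quad(\delta\in\Delta),\qquad w_{B,\chi}(t)=\sum_{b\in B,\ \chi_b=\chi}t^{\deg b}.\]
\end{definition}

\begin{example}
\label{FirstBasis}
Any lift of a basis of $\Pi/\Phi(\Pi)$ consisting of eigenvectors of $\Delta$ is a good basis of $\Pi$. All its elements have degree $1$.
\end{example}

\begin{remark}
\label{Order}
Let $B$ be a good basis of $\Pi'$. Expand an element $a$ of $\F_p[[\Pi']]\subset\Lambda$ as a power series in the $b-1$, and give $b-1$ the degree $\deg b$. Then $v(a)$ is the least degree of a monomial occurring in $a$. Indeed, the monomials of least degree cannot cancel in $\mathrm{gr}\,\Lambda$, because the $\ini(b)$ satisfy no relation.
\end{remark}

The following lemma is the index $p$ step from \cite{EJ}, with characters added.

\begin{lemma}[Eliminating one generator]
\label{Step}
Let $B$ be a good basis of an open subgroup $\Pi'$, and let $b\in B$. Let $\Pi''$ be the kernel of the map $\Pi'\to\Z/p$ sending $b$ to $1$ and $B-\{b\}$ to $0$. For $y\in B-\{b\}$, put $y_0=y$ and $y_{k+1}=by_kb^{-1}y_k^{-1}$. Then
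\[ B'=\{b^p\}\cup\{y_k\mid y\in B-\{b\},\ 0\leq k<p\}\]
is a good basis of $\Pi''$, with $\deg b^p=p\deg b$ and $\deg y_k=\deg y+k\deg b$. Moreover,
\begin{equation}
\label{eq:step}
1-V_{B'}(\delta,t)=(1+z+\cdots+z^{p-1})\,(1-V_B(\delta,t)),\qquad z=\chi_b(\delta)\,t^{\deg b}.
\end{equation}
\end{lemma}
\begin{proof}
By Schreier's theorem, $b^p$ and the elements $b^kyb^{-k}$ with $0\leq k<p$ form a basis of $\Pi''$. Let $\sigma$ denote conjugation by $b$ on $\Pi''/\Phi(\Pi'')$. The classes of $b^kyb^{-k}$ and $y_k$ are $\sigma^ky$ and $(\sigma-1)^ky$. These two families differ by a unitriangular matrix, so $B'$ is also a basis.

Put $\xi=\ini(b)$ and $\eta=\ini(y)$. We have $b^p-1=(b-1)^p$ and $y_{k+1}-1=(by_k-y_kb)b^{-1}y_k^{-1}$. As the iterated commutators $\mathrm{ad}(\xi)^k\eta$ are nonzero, it follows that
\[ \ini(b^p)=\xi^p,\qquad\ini(y_k)=\mathrm{ad}(\xi)^k\eta.\]
These are eigenvectors of the stated degrees, with characters $\chi_b^p$ and $\chi_b^k\chi_y$.

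To see that they satisfy no relation, order the words of each length in the letters $\ini(B)$ lexicographically, with $\xi$ as the largest letter. The largest words occurring in the above forms are $\xi^p$ and the $\xi^k\eta$ with $k<p$. None of these words is an initial segment of another. Distinct products of the forms therefore have distinct largest words, and so are linearly independent.

Finally, we have $V_{B'}=z^p+(1+z+\cdots+z^{p-1})(V_B-z)$, which is equivalent to \eqref{eq:step}.
\end{proof}

\begin{construction}[Good bases of $\Pi_N$]
\label{Elim}
Let $B_0$ be a basis as in Example~\ref{FirstBasis}. Given $B_j$, choose $b_j\in B_j$ of least degree, and let $B_{j+1}$ be the result of applying Lemma~\ref{Step} to $b_j$. This step removes $b_j$ and only adds elements of larger degree. Hence $\deg b_j$ is nondecreasing and tends to infinity.

Fix $N$, and let $j$ be the first index with $\deg b_j\geq N$. We claim that $B(N):=B_j$ is a basis of $\Pi_N$. It is contained in $\Pi_N$, so it suffices to show by induction on $i\leq j$ that the closed subgroup generated by $B_i$ contains each $g\in\Pi_N$. Assume this for some $i<j$. As $\deg b_i<N$, Remark~\ref{Order} shows that the coefficient of $b_i-1$ in the expansion of $g-1$ is zero. This coefficient is the exponent sum of $b_i$ in $g$ modulo $p$, so $g$ lies in the subgroup generated by $B_{i+1}$.
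\end{construction}

\begin{proposition}[Equidistribution of the weight]
\label{Equi}
Fix a real number $\tau$ with $1/d<\tau<1$, and put $W_N=V_{B(N)}(1,\tau)$. As $N\to\infty$, we have $W_N\to\infty$, and
\[ w_{B(N),\chi}(\tau)=\Big(\frac1{|\Delta|}+o(1)\Big)W_N\]
for every character $\chi$ of $\Delta$.
\end{proposition}
\begin{proof}
Put $f_i(\delta,t)=\sum_{k=0}^{p-1}\big(\chi_{b_i}(\delta)t^{\deg b_i}\big)^k$ and $a(\delta)=\sum_{b\in B_0}\chi_b(\delta)$. Then $a(1)=d$, while $a(\delta)\neq d$ for $\delta\neq1$ since $\Delta$ acts faithfully on $\Pi/\Phi(\Pi)$. Iterating \eqref{eq:step} gives
\begin{equation}
\label{eq:V}
V_{B_j}(\delta,t)=1+(a(\delta)t-1)\prod_{i<j}f_i(\delta,t).
\end{equation}
The left side tends to $0$ in $\mathbf{C}[[t]]$ as $j\to\infty$, so we get an identity of formal power series
\begin{equation}
\label{eq:prod}
\prod_{i\geq0}f_i(\delta,t)=\frac1{1-a(\delta)t}.
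\end{equation}
For $\delta=1$, all coefficients are nonnegative, so we may substitute $t=\tau$. As $d\tau>1$, the product $\prod_if_i(1,\tau)$ diverges. By \eqref{eq:V}, we get $W_N\to\infty$.

Now fix $\delta\neq1$, and let $J$ be the set of indices $i$ with $\chi_{b_i}(\delta)\neq1$. We claim that
\begin{equation}
\label{eq:div}
\sum_{i\in J}\tau^{\deg b_i}=\infty.
\end{equation}
Suppose not. The polynomials $f_i$ have no zeros in $|t|<1$, so the product $\prod_{i\in J}f_i(\delta,t)/f_i(1,t)$ then converges absolutely on $|t|<\tau$ to a holomorphic function $\phi$ without zeros. The factors with $i\notin J$ are equal to $1$, so \eqref{eq:prod} gives $(1-a(\delta)t)\,\phi(t)=1-dt$ on this disc. At $t=1/d$, the right side vanishes and the left side does not. This contradiction proves \eqref{eq:div}.

If $|\zeta|=1$ and $0\leq r\leq1$, then $|1+\zeta r|\leq1+r-\frac12(1-\mathrm{Re}\,\zeta)r$. Since also $f_i(1,\tau)\leq p$, there is a constant $c>0$ such that
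\[ \frac{|f_i(\delta,\tau)|}{f_i(1,\tau)}\leq1-c\,\tau^{\deg b_i}\qquad\text{for all }i\in J.\]
By \eqref{eq:div}, the product of these ratios is $0$. Using \eqref{eq:V}, we obtain $V_{B(N)}(\delta,\tau)=o(W_N)$. The proposition now follows from the formula $w_{B,\chi}(\tau)=|\Delta|^{-1}\sum_\delta\chi(\delta)^{-1}V_B(\delta,\tau)$.
\end{proof}

\section{Infinite quotients with trivial action}
\label{sec:Quot}

We now prove Theorem~\ref{CoinvIntro}, in a form that also controls inertia. We first recall the weighted Golod--Shafarevich inequality (Theorem~\ref{GSV}), and then count the relations needed to make a group act trivially (Proposition~\ref{Criterion}).

\begin{theorem}[Golod--Shafarevich, Vinberg; see {\cite[\S 2]{Ershov}}]
\label{GSV}
Let $Q=\F_p\llangle U_1,\dots,U_m\rrangle$, where $U_i$ has degree $n_i\geq1$. Let $A$ be the quotient of $Q$ by the closed two-sided ideal generated by finitely many series $r_k$, where $r_k$ only involves monomials of degree $\geq m_k\geq1$. If
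\[ 1-\sum_i\tau^{n_i}+\sum_k\tau^{m_k}<0\]
for some $\tau\in(0,1)$, then $A$ is infinite dimensional.
\end{theorem}
\begin{proof}
We recall the short argument. Let $\mathfrak{r}$ be the ideal in question. Let $Q_n\subset Q$ consist of the series involving only monomials of degree $\geq n$, let $A_n$ be its image in $A$, and put $a_n=\dim A/A_{n+1}$, so $a_n=0$ for $n<0$. Fix $n\geq0$. Since $Q_1=\bigoplus_iQU_i$, the space $Q_1/(\mathfrak{r}Q_1+Q_{n+1})$ has dimension $\sum_ia_{n-n_i}$. The image of $Qr_k$ in it has dimension at most $a_{n-m_k}$, and the quotient by all these images is $A_1/A_{n+1}$. Thus
\[ a_n-\sum_ia_{n-n_i}+\sum_ka_{n-m_k}\geq1.\]
If the $a_n$ were bounded, then multiplying by $\tau^n$ and summing would contradict the hypothesis.
\end{proof}

\begin{notation}
\label{NotAct}
Keep Notation~\ref{NotPi}. Assume that the action of $\Delta$ extends to a continuous action of a profinite group $G=G^0\rtimes\Delta$ on $\Pi$, where $G^0$ is a finitely generated pro-$p$ group acting trivially on $\Pi/\Phi(\Pi)$. Let $s$ be the minimal number of generators of $G^0$.
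\end{notation}

\begin{proposition}[A criterion for infinite coinvariants]
\label{Criterion}
Let $B$ be a good basis of a $G$-stable open normal subgroup $\Pi'\subset\Pi$. Assume that for some $\tau\in(0,1)$ we have
\begin{equation}
\label{eq:crit}
w_{B,1}(\tau)>1+s\tau\max_\chi w_{B,\chi}(\tau).
\end{equation}
Let $\Sigma\subset\Pi$ be a finite set. Then there is a closed normal subgroup $R\subset\Pi'$ such that:
\begin{enumerate}
\item the group $\Pi'/R$ is infinite;
\item $R$ is $G$-stable, and $G$ acts trivially on $\Pi'/R$;
\item for some $e\geq0$, the group $R$ contains all $\Pi$-conjugates of $c^{p^e}$ for all $c\in\Sigma$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\Lambda'=\F_p[[\Pi']]$, with augmentation ideal $\mathfrak{n}$. It is a $G$-stable subring of $\Lambda$. All ideals below are closed and two-sided.

First, we choose coordinates on $\Lambda'$ that diagonalize $\Delta$. For $b\in B$, put
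\[ u_b=\frac1{|\Delta|}\sum_{\delta\in\Delta}\chi_b(\delta)^{-1}\,(\delta(b)-1)\in\mathfrak{n}.\]
This is an eigenvector with character $\chi_b$ and leading form $\ini(b)$. Passing to associated graded rings and using Remark~\ref{Order}, we see that $\Lambda'=\F_p\llangle u_b\mid b\in B\rrangle$. We also see that $v(a)$ is the least degree of a monomial in the $u_b$ occurring in $a \in \Lambda'$, where $u_b$ has degree $\deg b$.

Next, we describe the relations imposed by $G^0$. The ring $\Omega=\F_p[[G^0]]$ acts continuously on $\Lambda$ and preserves $\Lambda'$. Let $I\subset\Omega$ be its augmentation ideal. Since $G^0$ acts trivially on $\mathfrak{m}/\mathfrak{m}^2$, it acts trivially on $\mathrm{gr}\,\Lambda$, so $I\cdot\mathfrak{m}^n\subset\mathfrak{m}^{n+1}$ for all $n$. The space $I/I^2$ has dimension $s$. Lift a basis to elements $\theta_1,\dots,\theta_s\in I$ that are eigenvectors for conjugation by $\Delta$, with characters $\psi_1,\dots,\psi_s$. By Nakayama's lemma, $I=\sum_j\theta_j\Omega$. The element $\theta_j\cdot u_b\in\Lambda'$ is an eigenvector with character $\psi_j\chi_b$, and
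\begin{equation}
\label{eq:deg}
v(\theta_j\cdot u_b)\geq\deg b+1.
\end{equation}

Let $\mathfrak{a}\subset\Lambda'$ be the ideal generated by $I\cdot\Lambda'$. We claim that it is generated by the $\theta_j\cdot u_b$. As $\Lambda'$ is $\mathfrak{n}$-adically complete, it suffices to check this modulo the closure $\mathfrak{a}'$ of $\mathfrak{n}\mathfrak{a}+\mathfrak{a}\mathfrak{n}$. For $\gamma\in G^0$ and $y,z\in\mathfrak{n}$, we have
\[ \gamma(yz)-yz=\gamma(y)\,(\gamma(z)-z)+(\gamma(y)-y)\,z\in\mathfrak{a}',\]
so $I\cdot\mathfrak{n}^2\subset\mathfrak{a}'$. Now $I\cdot\Lambda'=\sum_j\theta_j\cdot\Lambda'$, the ring $\Lambda'$ is spanned by $1$, the $u_b$ and $\mathfrak{n}^2$, and $\theta_j\cdot1=0$. This proves the claim.

Take $e$ so large that $p^e\geq[\Pi:\Pi']$. The $\Pi$-conjugates of the elements $c^{p^e}$, for $c\in\Sigma$, then lie in $\Pi'$. They have degree $\geq p^e$, and form at most $|\Sigma|\,[\Pi:\Pi']$ conjugacy classes of $\Pi'$; let $\Sigma_e$ be a set of representatives. Let $\mathfrak{b}\subset\Lambda'$ be the ideal generated by $\mathfrak{a}$, the $u_b$ with $\chi_b\neq1$, and the $c'-1$ with $c'\in\Sigma_e$. Put
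\[ A=\Lambda'/\mathfrak{b},\qquad R=\ker(\Pi'\to A^\times).\]
Property (3) holds by construction. For (2), it suffices to see that $\gamma(y)\equiv y \bmod\mathfrak{b}$ for all $\gamma\in G$ and $y\in\Lambda'$. For $\gamma\in G^0$, this holds as $\mathfrak{a}\subset\mathfrak{b}$. For $\gamma\in\Delta$, both sides are continuous ring homomorphisms $\Lambda'\to A$, and they agree on each $u_b$.

It remains to prove (1). The algebra $A$ is a quotient of $\F_p\llangle u_b\mid\chi_b=1\rrangle$. Its relations are obtained from the $\theta_j\cdot u_b$ and the $c'-1$ by setting the other variables equal to zero. This substitution does not decrease $v$, and it kills every eigenvector with nontrivial character. So $\theta_j\cdot u_b$ contributes a relation only if $\chi_b=\psi_j^{-1}$. By \eqref{eq:deg}, the quantity appearing in Theorem~\ref{GSV} is at most
\[ 1-w_{B,1}(\tau)+\tau\sum_{j=1}^sw_{B,\psi_j^{-1}}(\tau)+|\Sigma|\,[\Pi:\Pi']\,\tau^{p^e}.\]
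By \eqref{eq:crit}, this is negative for $e\gg0$, and then $A$ is infinite dimensional. Since the image of $\Pi'/R$ spans a dense subspace of $A$, the group $\Pi'/R$ is infinite.
\end{proof}

\begin{theorem}[Coinvariants of deep Zassenhaus subgroups]
\label{Coinv}
In the situation of Notation~\ref{NotAct}, assume that $s<d$. Then for all $N\gg0$ and all finite sets $\Sigma\subset\Pi$, the conclusion of Proposition~\ref{Criterion} holds for $\Pi'=\Pi_N$.
\end{theorem}
\begin{proof}
Choose $\tau\in(1/d,1)$ with $s\tau<1$, and take $B=B(N)$. By Proposition~\ref{Equi},
\[ w_{B,1}(\tau)-s\tau\max_\chi w_{B,\chi}(\tau)=\Big(\frac{1-s\tau}{|\Delta|}+o(1)\Big)W_N\longrightarrow\infty.\]
Thus \eqref{eq:crit} holds for $N\gg0$.
\end{proof}

\section{From coinvariants to split towers}

In this section, we apply Theorem~\ref{Coinv} to the fundamental group from \S\ref{sec:Covers}, and translate the outcome into a tower of curves.

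\begin{theorem}[The main theorem]
\label{Main}
There are a tower $\cdots\to\cC_1\to\cC_0$ of curves of genus $\geq2$ over $\Z[1/p]$ and a section $P\in\cC_0(\Z[1/p])$ such that $\cC_n\to\cC_0$ is a finite \'etale Galois cover of degree $p^n$, and the preimage of $P$ in $\cC_n$ is a disjoint union of $p^n$ sections.
\end{theorem}
\begin{proof}
Take $D=\{0\}\cup\mu_p$ in Notation~\ref{NotD}, and let $M$, $\Pi$ and $G$ be as in Construction~\ref{Action} and Notation~\ref{NotG}. By Lemma~\ref{Frattini} and Proposition~\ref{Count}, we have $S=\{p\}$, and the hypotheses of Theorem~\ref{Coinv} hold. Apply it to the set $\Sigma=\{c_a\mid a\in D\cup\{\infty\}\}$ of inertia generators. We obtain an integer $N$ and an infinite pro-$p$ quotient $H=\Pi_N/R$ on which $G_\Q$ acts trivially. Put $F_\infty=M^R$. This field is $G_\Q$-stable, and the actions of $H$ and $G_\Q$ on it commute.

First, we remove the ramification. The inertia groups of $\Pi_N$ are its intersections with those of $\Pi$, and they form finitely many conjugacy classes in $\Pi_N$. Their images in $H$ are finite by property (3) in Proposition~\ref{Criterion}. Hence there is an open normal subgroup $H_0\subset H$ that meets all these images trivially. As $H_0$ is an infinite pro-$p$ group, we can choose open normal subgroups $H_0\supset H_1\supset\cdots$ of $H_0$ with $[H_0:H_n]=p^n$. Put $F_n=F_\infty^{H_n}$. Then $F_n$ is a $G_\Q$-stable finite extension of $\Qbar(x)$, and $F_n/F_0$ is everywhere unramified with group $H_0/H_n$.

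Next, we descend to $\Z[1/p]$. Put $E_n=F_n^{G_\Q}$. Since $H_0/H_n$ commutes with $G_\Q$ and $E_n\otimes_\Q\Qbar=F_n$, the extension $E_n/E_0$ is Galois with group $H_0/H_n$. Let $\cC_n$ be the normalization of $\PP^1_{\Z[1/p]}$ in $E_n$. By Proposition~\ref{GoodRed}, it is a curve over $\Z[1/p]$. The finite map $\cC_n\to\cC_0$ is \'etale on the generic fibre and over $U$, and hence outside a set of codimension $2$. By purity of the branch locus, it is \'etale, and so is a torsor under the constant group $H_0/H_n$.

To find the section, note that the elements of $E_n$ are Puiseux series with rational coefficients. The $x$-adic valuation therefore restricts to a place of $E_n$ with residue field $\Q$. These places give compatible rational points, which extend by properness to compatible sections $P_n\in\cC_n(\Z[1/p])$. Put $P=P_0$. The pullback of the torsor $\cC_n\to\cC_0$ along $P$ has the section $P_n$, so it is trivial. That is, it consists of $p^n$ disjoint sections.

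Finally, for any prime $q\neq p$, we get $\#\cC_n(\F_q)\geq p^n$. By the Hasse--Weil bound, the genus $g_n$ of $\cC_n$ tends to infinity. Since $g_n-1=p^n(g_0-1)$, we have $g_n\geq2$ for all $n$.
\end{proof}

\begin{remark}[Three-point covers]
The field $M$ used above is also the maximal pro-$p$ extension of $\Qbar(x^p)$ unramified outside $x^p\in\{0,1,\infty\}$. So all the curves $\cC_{n,\Qbar}$ are three-point covers whose monodromy group is a $p$-group. As $N$ may be taken arbitrarily large, one can arrange that $\cC_{0,\Qbar}$ dominates any given cover of this kind, such as the Fermat curve of degree $p^k$.
\end{remark}

\section{Regular pro-$p$ extensions of $\Q(x)$}

We end with an application of Proposition~\ref{Criterion} to the group $\Pi$ itself. For this, we enlarge the set of branch points. As in \cite{KP,Chenal}, the point is that one can choose $d$ branch points with only $O(d/\log d)$ primes of bad reduction.

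\begin{theorem}
\label{Regular}
There is a Galois extension $E/\Q(x)$, regular over $\Q$ and with finitely many branch points, whose group is an infinite finitely generated pro-$p$ group.
\end{theorem}
\begin{proof}
For $T\gg0$, let $D$ be the set of $a\in\mathcal{O}_K$ all of whose complex conjugates have absolute value at most $T$, and use the notation of \S\ref{sec:Covers}. All implied constants below depend only on $p$. As $[K:\Q]=p-1$, we have $d\asymp T^{p-1}$. The norm of a difference of two elements of $D$ is at most $(2T)^{p-1}=O(d)$ in absolute value. Chebyshev's bound gives $|S|=O(d/\log d)$, whence $s=O(d/\log d)$ by \eqref{eq:s}.

The elements of $D$ with nontrivial stabilizer in $\Delta$ lie in proper subfields of $K$, so there are $o(d)$ of them. Each free orbit of $\Delta$ in $D$ contributes one dimension to $\mathrm{Map}(D,\mu_p)^\Delta$. By Lemma~\ref{Frattini}, the dimension $d_1$ of $(\Pi/\Phi(\Pi))^\Delta$ is thus at least $(1+o(1))\,d/(p-1)$. So we may fix $T$ such that $d_1>2$ and $d_1^2>4sd$.

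Let $B$ be a basis of $\Pi$ as in Example~\ref{FirstBasis}, and put $\tau=2/d_1$. Then
\[ w_{B,1}(\tau)=2>1+\frac{4sd}{d_1^2}\geq1+s\tau\max_\chi w_{B,\chi}(\tau).\]
Proposition~\ref{Criterion} gives an infinite quotient $H=\Pi/R$ on which $G_\Q$ acts trivially. Put $E=(M^R)^{G_\Q}$. Then $E\otimes_\Q\Qbar=M^R$, so $E$ is regular over $\Q$ and unramified outside $D\cup\{\infty\}$. As $H$ commutes with $G_\Q$, the extension $E/\Q(x)$ is Galois with group $H$.
\end{proof}

\end{document}
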